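\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
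\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\title{Crepant models of smooth orders on threefolds\\
and a homological test for terminality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van den Bergh proved that a noncommutative crepant resolution of a Gorenstein
threefold is derived equivalent to a commutative one. This paper treats
arbitrary homologically homogeneous orders on threefolds, allowing both
ramification and a nontrivial Brauer class. We prove that every crepant model
of such an order carries a homologically homogeneous order with the same
derived category. The main step is a vanishing theorem for the lattice that
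maximises a degree along the exceptional divisors. For Calabi--Yau orders we
also show that the number of crepant divisors over a point is half the rank of
the Euler form. In particular, local Calabi--Yau orders of dimension three are
terminal.
\end{abstract}

\section{Introduction}

For a normal quasiprojective complex threefold $X$ and a central simple algebra
$A$ over $\C(X)$, an \emph{order} on $X$ is a coherent sheaf of
$\cO_X$-subalgebras $\Lambda\subset A$ with generic stalk $A$. We call
$\Lambda$ \emph{smooth} if it is homologically homogeneous~\cite{BH,SV}, i.e.,
if over each affine open set every simple module has projective dimension
three. Examples include skew group algebras of finite subgroups of $\GL(3,\C)$,
noncommutative crepant resolutions, and Sklyanin algebras that are finite over
their centres. A smooth order is hereditary at each prime divisor $E$, of some
index $m_E$ (see \S\ref{sec:hereditary}), and its \emph{ramification divisor}
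is $\Delta=\sum(1-1/m_E)E$. Ingalls and Yasuda~\cite{IY} showed that
$(X,\Delta)$ is klt.

Chan and Ingalls~\cite{CI1} developed the minimal model program for orders on
surfaces, where terminal orders turn out to have global dimension two. The
program was extended to higher dimensions in~\cite{C+}, and terminal orders on
threefolds are studied in~\cite{CI2}. On a threefold, however, a terminal model
is singular in general. The exception that is well understood is the case where
$A$ is a matrix algebra, $X$ is Gorenstein and $\Delta=0$. There Bridgeland,
King and Reid~\cite{BKR} and Van den Bergh~\cite{VdB} proved, for $X$ affine,
that a fine moduli space of modules over a smooth order $\Lambda$ is a crepant
resolution derived equivalent to $\Lambda$. Kawamata~\cite{Ka1,Ka2} obtained
related results for toroidal pairs and for subgroups of $\GL(3,\C)$. For general
$A$ no fine moduli space can exist, as a universal family would split $A$. This
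leaves the question of whether smoothness and the derived category survive the
passage from an order to its terminal models.

We answer this question for all crepant models. Write $e_E$ for the
ramification index of $A$ along a prime divisor $E$ over $X$. A projective
birational morphism $f\colon Y\to X$ with $Y$ normal is a \emph{crepant model}
of $\Lambda$ if $K_X+\Delta$ is $\Q$-Cartier (as it always is, by~\cite{IY})
and
\[
 f^*(K_X+\Delta)=K_Y+\Delta_Y,\qquad
 \Delta_Y=\sum_{E\subset Y}\Big(1-\frac1{m_E}\Big)E,
\]
where each $m_E$ is a positive multiple of $e_E$. The condition on the
coefficients is necessary if $\Delta_Y$ is to be the ramification divisor of an
order in $A$. Our main result is that nothing more is needed.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset A$ be a smooth order on a threefold $X$ and let
$f\colon Y\to X$ be a crepant model. There is a smooth order $\cA\subset A$ on
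$Y$ with ramification divisor $\Delta_Y$ such that $\bR f_*\cA=\Lambda$ and
\[
 \bR f_*\colon D^b(\operatorname{coh}\cA)\longrightarrow
 D^b(\operatorname{coh}\Lambda)
\]
is an equivalence.
\end{theorem}

The proof runs as follows. It is easy to write down an order $\cB$ on $Y$ with
the correct ramification, but $\cB$ may have higher direct images. We assign a
degree to $\cB$-lattices in $A$ and let $T$ be the largest lattice of maximal
degree. Along the exceptional divisors, quotients of $T$ then have nonnegative
degree while enlargements of $T$ have negative degree. This kills the first
local cohomology of $\cA=\mathcal{E}nd_{\cB}(T)$, and in dimension three
duality does the rest. Improving a sheaf by modifications along a divisor goes
back to Langton~\cite{La}, and $T$ is a relative of the optimal extensions of
Chen and Sun~\cite{CS}. Craw and Ishii~\cite{CrI} modify tautological bundles
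along the compact divisors of a crepant resolution, and obtain finiteness by
restricting to a general ample surface, as we do in Lemma~\ref{lem:bound}.

Our second theorem identifies the divisors that appear on a terminal model. A
smooth order is \emph{Calabi--Yau} if its dualising bimodule is locally
isomorphic to $\Lambda$. In this case $\Delta=0$ and $X$ has Gorenstein
canonical singularities. An order is \emph{terminal}~\cite{CI1,C+} if
$a(E;X,\Delta)+1-1/e_E>0$ for every exceptional divisor $E$ over $X$, where $a$
denotes the discrepancy. For a Calabi--Yau order the inequality fails precisely
when $a(E;X)=0$ and $e_E=1$, and we then call $E$ a \emph{crepant divisor of
$\Lambda$}. Put $\chi(F,S)=\sum(-1)^i\dim\Ext^i_\Lambda(F,S)$ for $S$ of finite
length, and let $K_x$ be the Grothendieck group of finite length modules
supported at a closed point $x\in X$.

\begin{theorem}\label{thm:euler}
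Let $\Lambda$ be a Calabi--Yau order on a threefold $X$.
\begin{enumerate}
\item $\Lambda$ is terminal if and only if $\chi(F,S)=0$ for every coherent
$\Lambda$-module $F$ with $\dim\Supp F\le1$ and every $S$ of finite length.
\item The rank of $\chi$ on $K_x$ is twice the number of crepant divisors of
$\Lambda$ with centre $x$.
\end{enumerate}
\end{theorem}

When $A$ is a matrix algebra, Theorem~\ref{thm:euler} follows from~\cite{VdB}
and Riemann--Roch. In general it detects which crepant divisors of the variety
$X$ the Brauer class ramifies along, see Example~\ref{ex:sklyanin}.

\begin{corollary}\label{cor:local}
Let $\Lambda$ be a Calabi--Yau order on a threefold $X$.
\begin{enumerate}
\item $\Lambda$ is derived equivalent to a terminal Calabi--Yau order on a
$\Q$-factorial crepant model.
\item If $\Lambda$ has only one simple module supported at $x$, then near $x$
the order $\Lambda$ is terminal and $X$ is $\Q$-factorial.
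\end{enumerate}
\end{corollary}

The hypotheses limit these results in two ways:
\begin{itemize}
\item Dimension three is essential to the proofs of
Propositions~\ref{prop:vanishing} and~\ref{prop:moduli}. We claim nothing in
higher dimensions.
\item The Calabi--Yau condition is not used in Theorem~\ref{thm:main}, but it is
used in Theorem~\ref{thm:euler}. Without it a terminal model need not be
crepant, and we do not know whether every local smooth order is terminal.
\end{itemize}

\noindent\textbf{Conventions} Modules are left modules unless stated otherwise.
We write $n$ for the degree of $A$, and $\trd$ and $\Nrd$ for the reduced trace
and norm. One rational $3$-form is fixed, and it defines the canonical divisor
on every model. Products of submodules of $A$ are taken inside $A$, and we
suppress $f^{-1}$ from the notation. `Reflexive' means coherent and reflexive
over the centre.

\section{Orders and their dualising bimodules}

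This section collects the facts about orders that we need, and constructs a
first approximation to the order of Theorem~\ref{thm:main}.

\subsection{Hereditary orders}\label{sec:hereditary}

Let $\cO$ be the local ring of a prime divisor $E$ on a normal model of $X$,
with uniformiser $t$. Lattices and orders over $\cO$ correspond bijectively to
those over the completion, so in this subsection we complete $\cO$ and $A$.
Then $A=\End_{\mathbb D}(V)$ for a right vector space $V$ over a division
algebra $\mathbb D$. If $\pi$ is a uniformiser of the valuation ring
$\cO_{\mathbb D}$, then $e=e_E$ is defined by
$\pi^e\cO_{\mathbb D}=t\cO_{\mathbb D}$. The hereditary orders $\Gamma\subset A$
are the stabilisers of strictly decreasing chains $(L_j)_{j\in\Z}$ of
$\cO_{\mathbb D}$-lattices in $V$ with $L_{j+\ell}=L_j\pi$ for some $\ell$. The
radical $J$ of $\Gamma$ is invertible, and
\[
 J^k=\{a\in A\mid aL_j\subset L_{j+k}\text{ for all }j\}\qquad(k\in\Z),
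\]
see \cite[\S39]{Re}. Thus $J^m=t\Gamma$ for $m=e\ell$, the \emph{index} of
$\Gamma$.

\begin{lemma}\label{lem:different}
We have $\{a\in A\mid\trd(a\Gamma)\subset t\cO\}=J$.
\end{lemma}
\begin{proof}
The left hand side is a two-sided $\Gamma$-lattice $I$. It contains $J$, whose
elements are topologically nilpotent. Let $k$ be maximal with $I\subset J^k$.
If $k\le0$ then $IJ^{-k}\subset I$ is an ideal of $\Gamma$ not contained in
$J$, so it contains a nonzero idempotent. The reduced trace of this idempotent
is a positive integer, which does not lie in $t\cO$. Hence $k\ge1$.
\end{proof}

In particular, if $m=1$ then the trace form on $\Gamma$ is perfect and $\Gamma$
is Azumaya.

\subsection{Smooth orders}\label{sec:smooth}

For an order $\cC\subset A$ on a normal model $Y$, the reduced trace identifies
the dualising bimodule $\sHom_{\cO_Y}(\cC,\omega_Y)$ with
\[
 \omega_\cC=\{a\in A\mid\trd(a\cC)\subset\cO_Y(K_Y)\}.
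\]
If $\cC$ is hereditary of index $m$ at $E$ then Lemma~\ref{lem:different} gives
\begin{equation}\label{eqn:omega}
 (\omega_\cC)_E=t^{-1-\ord_EK_Y}J,\qquad\text{where }J^m=t\,\cC_E.
\end{equation}

Let $\Lambda$ be smooth and write $\w=\omega_\Lambda$. We use the following
facts from~\cite{BH} and \cite[\S2]{SV}. The sheaf $\Lambda$ is
Cohen--Macaulay, each stalk $\Lambda_\xi$ has global dimension
$\dim\cO_{X,\xi}$, and the bimodule $\w$ is invertible. If $X$ is affine then
$\Lambda$ has a resolution of length three by finitely generated projective
modules over $\Lambda^e=\Lambda\otimes_\C\Lambda^{\mathrm{op}}$, and
\begin{equation}\label{eqn:bimodule}
 \Lambda^!:=\bR\!\Hom_{\Lambda^e}(\Lambda,\Lambda^e)\cong\w^{-1}[-3].
\end{equation}

Suppose $\Lambda$ is Calabi--Yau. Then $\w$ is locally generated by a central
element, so (\ref{eqn:omega}) shows that $K_X$ is Cartier and that $\Lambda$ is
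Azumaya in codimension one. The centre of a smooth order has rational
singularities~\cite{SV}, hence $X$ is Gorenstein and canonical. Moreover,
finite length modules over $\Lambda_\xi$ satisfy Serre duality: $\Ext^i(M,N)$
is Matlis dual to $\Ext^{h-i}(N,M)$, where $h=\dim\cO_{X,\xi}$, see
\cite[\S3]{IR}.

\subsection{An order with the correct ramification}

From here until the end of \S\ref{sec:main} we work in the situation of
Theorem~\ref{thm:main}. Fix a positive integer $r$, divisible by every $m_E$,
such that $r(K_X+\Delta)$ is Cartier. Then
\begin{equation}\label{eqn:period}
 \w^r=\Lambda\big(r(K_X+\Delta)\big),
\end{equation}
since both sides are reflexive and they agree in codimension one by
(\ref{eqn:omega}).

\begin{proposition}\label{prop:B}
There is a reflexive order $\cB\supset\Lambda$ on $Y$, hereditary in
codimension one and equal to $\Lambda$ at every nonexceptional divisor, such
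that $\omega_\cB=\w\cB=\cB\w$.
\end{proposition}
\begin{proof}
As $\w$ is locally projective on both sides, all the sheaves in question are
reflexive. It is therefore enough to construct the completed stalk at each
exceptional divisor $E$. Let $\xi$ be the image of the generic point of $E$,
and use the notation of \S\ref{sec:hereditary} with $m=m_E$ and $\ell=m/e$. Put
\[
 \Lambda'=\cO\Lambda_\xi\quad\text{and}\quad\z=t^{1+\ord_EK_Y}\cO\w_\xi .
\]
Then $\z$ is an invertible fractional ideal of the order $\Lambda'$, and
$\z^r=t^{r/m}\Lambda'$ by (\ref{eqn:period}) and crepancy. Choose a
$\Lambda'$-stable $\cO_{\mathbb D}$-lattice $L'\subset V$ and set
\[
 L=\sum_{a,b\in\Z,\ a\ge b\ell}\z^aL'\pi^{-b}.
\]
The summand is unchanged by $(a,b)\mapsto(a+r\ell,b+r)$ and shrinks under
$a\mapsto a+r$, so $L$ is a lattice. By construction $\z L\subset L$ and
$\z^\ell L=L\pi$. The chain $L_j=\z^jL$ is therefore strictly decreasing, and
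its stabiliser $\Gamma$ is a hereditary order containing $\Lambda'$. We have
$\z\subset J$ and $\z^{-1}\subset J^{-1}$, whence
$J=\z\z^{-1}J\subset\z\Gamma\subset J$. Likewise $J=\Gamma\z$, and the result
follows from (\ref{eqn:omega}).
\end{proof}

\section{Balanced lattices}

In this section we replace $\cB$ by the endomorphism algebra of a well chosen
right $\cB$-module. Fix a point $\xi\in X$ of codimension $d+1$, where $d=1$ or
$2$. Let $Z$ be the closed fibre of $Y_\xi=Y\times_X\Spec\cO_{X,\xi}$ and let
$j$ be the inclusion of its complement. For a reflexive sheaf $M$ on $Y_\xi$,
put $M_\infty=j_*j^*M$. Every nonzero coherent subsheaf of $M_\infty/M$ is
supported on $Z$ and is pure of dimension $d$.

We write $\bD$ for Grothendieck duality on $Y$ or $Y_\xi$, shifted so that
$\mathcal H^0\bD M=\sHom(M,\omega_Y)$.

\subsection{The degree function}

Fix a very ample divisor $H$ on $Y$. For a coherent sheaf $F$ supported on $Z$,
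put $\chi(F)=\sum(-1)^i\length H^i(F)$ and
\[
 \deg_0F=\begin{cases}\chi(F)&\text{if }d=1,\\
 \chi(F)-\chi(F(-H))&\text{if }d=2.\end{cases}
\]
If $F$ is a right $\cB$-module then so is
$F\otimes_\Lambda\w=F\otimes_\cB\omega_\cB$, and we define
\[
 \deg F=\sum_{i=0}^{r-1}\deg_0(F\otimes_\Lambda\w^i).
\]
This additive function is invariant under $\otimes_\Lambda\w$ by
(\ref{eqn:period}). It is nonnegative if $\dim F<d$, while for $\dim F=d$ the
\emph{multiplicity} $\deg F(H)-\deg F$ is a positive integer.

\begin{lemma}\label{lem:bound}
Let $M$ be a reflexive sheaf on $Y_\xi$. There is a constant $c$ such that
$\deg_0(M/M')\ge-c$ and $\deg_0(M''/M)\le c$ for all reflexive sheaves
$M'\subset M\subset M''$ that agree with $M$ off $Z$.
\end{lemma}
\begin{proof}
If $d=1$ put $\Sigma=Y_\xi$. If $d=2$ let $\Sigma\subset Y_\xi$ be a member of
$|H|$ containing no exceptional divisor. In both cases
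$\deg_0(M/M')=\chi((M/M')|_\Sigma)$, since $M/M'$ is pure. The morphism
$\Sigma\to\Spec\cO_{X,\xi}$ has fibres of dimension at most one and is finite
away from $\xi$. So $H^1(M|_\Sigma)$ has finite length and surjects onto
$H^1((M/M')|_\Sigma)$. This gives the first bound.

Now put $F=M''/M$ and $G=\mathcal H^0\bD M/\mathcal H^0\bD M''$. If $d=1$ then
$G=\bD F[1]$, so $\deg_0G=-\deg_0F$ by duality. If $d=2$ then $M''$ and $F$ are
Cohen--Macaulay off a finite set, so the natural map $G\to\bD F[1]$ has a cone
of finite length. Hence $\chi(G(kH))-\chi(F(-kH))$ is independent of $k$, which
gives $\deg_0G(H)=-\deg_0F$. The second bound therefore follows from the first,
applied to $\mathcal H^0\bD M$ or to its twist by $H$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{definition}
A reflexive right $\cB$-module $T$ on $Y_\xi$ is \emph{balanced} if
\begin{enumerate}
\item[(i)] every quotient module of $T$ supported on $Z$ has nonnegative
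degree; and
\item[(ii)] every nonzero coherent submodule of $T_\infty/T$ has negative
degree.
\end{enumerate}
\end{definition}

Both conditions are preserved by finite direct sums, by direct summands and by
$\otimes_\Lambda\w^{\pm1}$.

\begin{lemma}\label{lem:exist}
Every reflexive right $\cB$-module $T_0$ on $Y_\xi$ agrees off $Z$ with a
balanced one.
\end{lemma}
\begin{proof}
Consider coherent submodules $T\subset(T_0)_\infty$ that agree with $T_0$ off
$Z$, and put
\[
 \rho(T)=\deg\big((T+T_0)/T_0\big)-\deg\big(T_0/(T\cap T_0)\big).
\]
For $T\subset T'$ we have $\rho(T')-\rho(T)=\deg(T'/T)$. In particular, passing
to the reflexive hull does not decrease $\rho$. Lemma~\ref{lem:bound}, applied
to the sheaves $T_0\otimes_\Lambda\w^i$, shows that $\rho$ is bounded above.
Let $T_1$ be a reflexive module at which the maximum is attained.

If the maximum is also attained at a reflexive $T\supset T_1$, then the
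multiplicity of $T/T_1$ equals $\deg(T/T_1)(H)$. This is bounded, by
Lemma~\ref{lem:bound} for the sheaves $T_1(H)\otimes_\Lambda\w^i$. Choose such
a $T$ with the largest multiplicity. Then (i) holds because $\rho(T)$ is
maximal. If $T'\supsetneq T$ violated (ii), its reflexive hull would attain the
maximum with a larger multiplicity.
\end{proof}

\begin{lemma}\label{lem:hom}
Let $T$ and $T'$ be balanced. Let $N\subset Z$ be a finite set of closed
points, assumed empty if $d=1$. Then every homomorphism of right $\cB$-modules
$T\to T'_\infty/T'$ defined on $Y_\xi\setminus N$ is zero.
\end{lemma}
\begin{proof}
The image extends across $N$ both to a quotient $G$ of $T$ supported on $Z$ and
to a coherent submodule $G'$ of $T'_\infty/T'$. We have $\deg G=\deg G'$.
Indeed, for $d=2$ both degrees can be computed by derived restriction to a
member of $|H|$ that misses $N$. Conditions (i) and (ii) now force $G'=0$.
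\end{proof}

\subsection{The order $\cA$}

\begin{proposition}\label{prop:A}
There is a reflexive order $\cA\supset\Lambda$ on $Y$, hereditary in
codimension one with ramification divisor $\Delta_Y$, such that
$f_*\cA=\Lambda$ and $\omega_\cA=\w\cA=\cA\w$, and such that
\begin{equation}\label{eqn:H1Z}
 H^1_{Z\setminus N}(Y_\xi\setminus N,\cA)=
 H^1_{Z\setminus N}(Y_\xi\setminus N,\omega_\cA)=0
\end{equation}
for every $\xi$ of codimension two or three and every $N$ as in
Lemma~\ref{lem:hom}.
\end{proposition}
\begin{proof}
We first find a reflexive right $\cB$-module $T\subset A$, equal to $\cB$ at
the nonexceptional divisors, that is balanced over every $\xi$ and satisfies
\begin{equation}\label{eqn:compatible}
 \Lambda T=T\quad\text{and}\quad\w T=T\w .
\end{equation}
Suppose $T_0$ satisfies (\ref{eqn:compatible}), as $\cB$ does, and fix $\xi$.
By Lemma~\ref{lem:exist} we may change the stalks of $T_0$ at the divisors
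whose generic points map to $\xi$ so as to obtain a module $T$ that is balanced
over $\xi$. Left multiplication by $\lambda\in\Lambda_\xi$ gives a map
$T\to T_\infty/T$, which vanishes by Lemma~\ref{lem:hom}. Thus $\Lambda T=T$.
Next,
\[
 T'=\w T\w^{-1}\cong\w\otimes_\Lambda T\otimes_\Lambda\w^{-1}
\]
is balanced over $\xi$ because $\w$ is projective, and it agrees with $T$ off
$Z$. The natural maps $T\to T'_\infty/T'$ and $T'\to T_\infty/T$ vanish by
Lemma~\ref{lem:hom}, so $T'=T$. Hence $T$ again satisfies
(\ref{eqn:compatible}).

Starting from $\cB$, we perform this operation at the finitely many centres of
exceptional divisors, taking the curves before the points. No step alters the
module on $Y_\xi$ for a point $\xi$ treated earlier. Over the remaining $\xi$
we have $\dim Z<d$, and every reflexive module is balanced. This constructs
$T$.

Put $\cA=\mathcal End_\cB(T)=\{a\in A\mid aT\subset T\}$. This reflexive order
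contains $\Lambda$ and agrees with it at the nonexceptional divisors, so
$f_*\cA=\Lambda$. At a prime divisor, $T$ is projective over the hereditary
order $\cB$. There $\cA$ is hereditary and equals $TT^\vee$, where
$T^\vee=\{a\mid aT\subset\cB\}$. So in codimension one
\[
 a\in\omega_\cA\iff T^\vee aT\subset\omega_\cB\iff
 aT\subset T\omega_\cB=\w T\iff a\in\w\cA .
\]
Also $\w\cA\w^{-1}=\cA$ by (\ref{eqn:compatible}), which proves
$\omega_\cA=\w\cA=\cA\w$. Taking $r$th powers and comparing (\ref{eqn:omega})
with (\ref{eqn:period}) shows that the ramification divisor is $\Delta_Y$.

Finally, as $\cA$ is torsion-free, the first group in (\ref{eqn:H1Z}) consists
of the sections over $Y_\xi\setminus N$ of
$\cA_\infty/\cA\subset\sHom_\cB(T,T_\infty/T)$. It vanishes by
Lemma~\ref{lem:hom}. So does the second, since the sheaf
$\omega_\cA=\w\otimes_\Lambda\cA$ on $Y_\xi$ is a summand of a sum of copies of
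$\cA$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We now show that the order of Proposition~\ref{prop:A} has the properties
stated in Theorem~\ref{thm:main}.

\subsection{Vanishing}

\begin{proposition}\label{prop:vanishing}
We have $R^if_*\cA=0$ for $i>0$, and $\cA$ is Cohen--Macaulay.
\end{proposition}
\begin{proof}
Grothendieck duality and local duality show that $H^i_Z(Y_\xi,\bD\cA)$ is the
Matlis dual of $H^{d+1-i}(Y_\xi,\cA)$. If $d=1$ then $\bD\cA=\omega_\cA$ on
$Y_\xi$, so $H^1(Y_\xi,\cA)=0$ by (\ref{eqn:H1Z}). The higher direct images are
therefore supported at closed points.

Let $\xi$ be a closed point. By what we have just shown,
\begin{equation}\label{eqn:punctured}
 H^1(Y_\xi\setminus Z,\cA)=H^2_\xi(\Lambda)=0,
\end{equation}
as $\Lambda$ is Cohen--Macaulay. Together with (\ref{eqn:H1Z}) for
$N=\emptyset$, this gives $H^1(Y_\xi,\cA)=0$.

Now let $N\subset Z$ be the finite set where the reflexive sheaf $\cA$ fails to
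be Cohen--Macaulay. Off $N$ we have $\bD\cA=\omega_\cA$, and local duality
gives $H^i_N(\bD\cA)=0$ for $i\ne3$. Hence $H^1_Z(Y_\xi,\bD\cA)$ injects into
$H^1_{Z\setminus N}(Y_\xi\setminus N,\omega_\cA)=0$, and so
$H^2(Y_\xi,\cA)=0$. The fibres have dimension at most two, so the first
assertion follows.

Combining $H^2(Y_\xi,\cA)=0$ with (\ref{eqn:punctured}) gives
$H^2_Z(Y_\xi,\cA)=0$. The outer terms of the exact sequence
\[
 H^1_{Z\setminus N}(Y_\xi\setminus N,\cA)\longrightarrow H^2_N(\cA)
 \longrightarrow H^2_Z(Y_\xi,\cA)
\]
thus vanish. So $\cA$ has depth three at each point of $N$, i.e., $N$ is empty.
\end{proof}

\subsection{The equivalence}

The remaining argument is a version of the indecomposability argument
of~\cite{BKR}. The functor $\Phi=\bR f_*$ has the left adjoint
$\Psi=\cA\Lotimes_\Lambda-$, which preserves bounded complexes because
$\Lambda$ is smooth. Whether the unit and counit are isomorphisms is a local
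question on $X$, so we assume $X$ is affine. The unit is an isomorphism by
Proposition~\ref{prop:vanishing}. For $M\in D^b(\operatorname{coh}\cA)$,
complete the counit to a triangle
\[
 \Psi\Phi M\longrightarrow M\longrightarrow M'\longrightarrow\Psi\Phi M[1].
\]
Then $\Phi M'=0$. Since $\bD\cA=\omega_\cA$, we have
$\bR\!\Hom_\cA(M',\omega_\cA)=\bR\Gamma(Y,\bD M')$, and this vanishes by
Grothendieck duality for $f$. Now $\cA=\omega_\cA\otimes_\Lambda\w^{-1}$ is a
summand of a sum of copies of $\omega_\cA$, and $\Psi\Phi M$ lies in the thick
subcategory generated by $\cA$. Therefore the triangle splits, and $M'$ is a
summand of $M$.

Take $M=\cA(kH)$. The summand $M'$ is torsion-free and vanishes where $f$ is an
isomorphism, so it is zero. Thus every $\cA(kH)$ lies in the image of $\Psi$.
For arbitrary $M$ we deduce by adjunction that $\bR\Gamma(Y,M'(-kH))=0$ for all
$k$, whence $M'=0$. This shows that $\Phi$ is an equivalence.

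In particular every simple $\cA$-module $S$ has finite projective dimension.
The group $\Ext^i_\cA(S,\omega_\cA)=H^i(\bD S)$ is nonzero exactly when $i=3$,
and $\omega_\cA$ is locally a projective generator. So $S$ has projective
dimension three and $\cA$ is smooth. This completes the proof of
Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Since $X$ is canonical, $\Lambda$ has finitely many crepant divisors
\cite[Proposition~2.36]{KM}. By \cite[Corollary~1.4.3]{BCHM} there is a
projective birational morphism $f\colon Y\to X$, with $Y$ normal and
$\Q$-factorial, whose exceptional divisors are exactly these. It is a crepant
model. The order $\cA$ is Calabi--Yau because $\omega_\cA=\w\cA$, and it has no
crepant divisors. This proves~(1).

In case (2), the equivalence shows that the Grothendieck group of coherent
$\cA$-modules supported on $f^{-1}(x)$ has rank one. If the fibre contained a
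curve $C$, then $\cA\otimes\cO_C$ and a simple module would have linearly
independent Hilbert polynomials. So $f$ is an isomorphism near $x$.
\end{proof}

\section{Crepant divisors via moduli of modules}\label{sec:moduli}

This section produces crepant divisors from the Euler form. We assume
throughout that $X=\Spec R$ and that $\Lambda$ is a smooth order with
$\omega_\Lambda\cong\Lambda$. The Azumaya locus $U\subset X$ is then
nonsingular, and its complement has codimension at least two. A finitely
generated module $F$ is \emph{null} if $\chi(F,S)=0$ for every $S$ of finite
length. One technical result on null modules is postponed to
Lemma~\ref{lem:norm}.

\subsection{The moduli space}\label{sec:git}

Let $1=\sum\varepsilon_i$ be a decomposition into orthogonal idempotents of
$\Lambda$, and let $\delta$ be the dimension vector of the $n$-dimensional
simple modules supported in $U$. Write $\Rep$ for the closure of the locus of
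these modules in the variety of representations with dimension vector $\delta$.
It is irreducible and is acted on by $G=\prod\GL(\delta_i)$. On $\Rep$ the
centre $R$ acts by scalars and the trace equals the reduced trace. The
invariants are generated by traces~\cite{LP}, so the quotient of $\Rep$ by $G$
is $X$.

Let $\theta=\sum\theta_i\,\chi(\Lambda\varepsilon_i,-)$, with $\theta_i\in\Z$,
satisfy $\theta(\delta)=0$. By King~\cite{Ki}, the $\theta$-semistable locus in
$\Rep$ has a good quotient $p\colon\Rep^{ss}\to\mathcal M_\theta$ that is
projective over $X$. Its closed points correspond to the direct sums of
$\theta$-stable modules that lie in $\Rep$. Write $\cS(y)$ for the set of
stable summands of the module $M_y$ corresponding to $y$. The morphism
$\mathcal M_\theta\to X$ is an isomorphism over $U$. The sheaf of covariants
\[
 \cC=\big(p_*\cO_{\Rep^{ss}}\otimes\End(\C^n)\big)^G
\]
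is an order in $A$ on $\mathcal M_\theta$ that contains $\Lambda$ and agrees
with it over $U$.

\begin{lemma}\label{lem:simples}
The simple $\cC$-modules at $y$ are the members of $\cS(y)$.
\end{lemma}
\begin{proof}
The orbit of $M_y$ is closed in $\Rep^{ss}$ and $G$ is reductive. So evaluation
maps the stalk $\cC_y$ onto the commutant of the stabiliser of $M_y$, which is
$\prod_{S\in\cS(y)}\End_\C(S)$. For $c$ in the kernel, the nonleading
coefficients of the characteristic polynomial vanish at $y$. Then
$c^n\in\mathfrak m_y\cC_y$ by Cayley--Hamilton, so the kernel is the radical.
\end{proof}

\subsection{Producing a crepant divisor}

\begin{proposition}\label{prop:moduli}
Let $F$ be a bounded complex of finitely generated $\Lambda$-modules with
$\Supp F\ne X$, whose class in $K_0(\Lambda)$ is an integral combination of the
$[\Lambda\varepsilon_i]$. Put $\theta=\chi(F,-)$ and suppose that
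\begin{enumerate}
\item[(a)] every prime divisor in $\Supp F$ has a nonzero principal multiple;
\item[(b)] every $\theta$-stable module of dimension at most $n$ supported in
$\Supp F$ is null; and
\item[(c)] $\theta(S)\neq0$ for some $S$ of finite length.
\end{enumerate}
Then $\Lambda$ has a crepant divisor.
\end{proposition}
\begin{proof}
Let $f\colon Y\to X$ be the normalisation of $\mathcal M_\theta$. There are
four steps, of which the third adapts the dimension count of~\cite{BKR}.

\medskip\textsc{Step 1:} We show that $f$ has an exceptional divisor $E$ with
$f(E)\subset\Supp F$. The determinant of $\bR\!\Hom_\Lambda(F,-)$ is the
linearisation defined by $\theta$, up to sign. Over $X\setminus\Supp F$ it has
an invariant trivialisation. So $f$ is an isomorphism there, and some $f$-ample
divisor is supported over $\Supp F$. If $f$ had no exceptional divisor then a
multiple of this ample divisor would be principal by (a). That would give
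$Y=\mathcal M_\theta=X$, and hence $\cC=\Lambda$ since $\Lambda$ is reflexive.
Every simple $\Lambda$-module would then be $\theta$-stable by
Lemma~\ref{lem:simples}, contrary to (c).

Let $\Gamma$ be the reflexive hull of $\cO_Y\cC$. Choose a nonsingular affine
open set $W\subset Y$ meeting $E$, on which $\Gamma$ is locally free, and such
that $f(W\setminus E)\subset U$. For $y\in W$ we write $\cS(y)$ for the set
attached to the image of $y$ in $\mathcal M_\theta$. Each such set occurs for
only finitely many $y$, because the multiplicities in $M_y$ are bounded. By
Lemma~\ref{lem:simples}, every finite-dimensional module over the fibre
$\Gamma(y)$ is an iterated extension of members of $\cS(y)$.

\medskip\textsc{Step 2:} We show that for $y,z\in E\cap W$ the sets $\cS(y)$
and $\cS(z)$ are equal or disjoint. Choose an arc $\Spec\C[[t]]\to W$ through
$y$ that is not contained in $E$. The pullback of $\Gamma$ is an order in
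$M_n(\C((t)))$, so it preserves a lattice $L\subset\C((t))^n$. The reduction
$L/tL$ is semistable, so $L$ defines an arc in $\Rep^{ss}$ over the chosen one.
Hence the set of stable factors of $L/tL$ is exactly $\cS(y)$.

The set $\cS(y)$ cannot be partitioned into two nonempty subsets with no
extensions between them. Otherwise the modules $L/t^kL$ would split compatibly,
so $L$ would split, whereas its generic fibre is simple. Note also that for a
given $S\in\cS(y)$ we may change $L$, keeping the same stable factors, so that
$S\subset L/tL$. Indeed, if $tL\subset L_1\subset L_2\subset L$ are consecutive
terms of a Jordan--H\"older filtration with $L_2/L_1=S$, replace $L$ by
$t^{-1}L_1$.

Suppose that $\cS(y)$ meets $\cS(z)$ but is not contained in it. Then there are
$S\in\cS(y)\cap\cS(z)$ and $S'\in\cS(y)\setminus\cS(z)$ with a nonsplit
extension in at least one direction. By (b) and Serre duality,
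\[
 0=\chi(S',S)=\dim\Ext^1(S,S')-\dim\Ext^1(S',S),
\]
so $\Ext^1(S',S)\ne0$. Take a lattice $L$ along an arc through $z$ with
$S\subset\overline L=L/tL$. Since $S'\notin\cS(z)$, both $\Hom(S',\overline L)$
and $\Ext^3(S',\overline L)=\Hom(\overline L,S')^*$ vanish. Thus
$\bR\!\Hom(S',L)$ is represented by a generically exact two-term complex of
free $\C[[t]]$-modules. Its only cohomology module has length zero by
Lemma~\ref{lem:norm}, so $\Ext^1(S',\overline L)=0$. But
$\Hom(S',\overline L/S)=0$, so $\Ext^1(S',S)$ injects into this group, a
contradiction.

\medskip\textsc{Step 3:} Regard $\Gamma$ as an algebra over $\cO(W)$. We show
that multiplication
\begin{equation}\label{eqn:epi}
 Q:=\Gamma\Lotimes_\Lambda\Gamma\longrightarrow\Gamma
\end{equation}
is an isomorphism. The bimodule resolution of $\Lambda$ represents $Q$ by a
complex of vector bundles on $W\times W$ in degrees $-3,\dots,0$. Its support
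lies in $W\times_XW$, which has dimension at most four. Its fibre at $(y,z)$ is
dual to $\bR\!\Hom_\Lambda(\Gamma(z),\Gamma(y)^*)$. By Serre duality and
Step~2, the fibre has no cohomology in degrees $0$ and $-3$ outside the union
of the diagonal and a closed set of dimension at most two.

Off this union, $Q$ is locally a generically exact two-term complex. The
support of such a complex is empty or a divisor, so $Q$ is exact there. Hence
$\Supp Q$ has codimension at least three. By the acyclicity lemma, $Q$ resolves
a Cohen--Macaulay sheaf of pure dimension three, which must be supported on the
diagonal. The map (\ref{eqn:epi}) is surjective, and it is an isomorphism off
$E$. Its kernel is therefore zero by purity.

\medskip\textsc{Step 4:} We show that $E$ is a crepant divisor of $\Lambda$. By
(\ref{eqn:bimodule}) there is a Hochschild class
\[
 \eta\in\HH_3(\Lambda)=\Hom_{D(\Lambda^e)}(\Lambda^![3],\Lambda)
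\]
that is an isomorphism. Apply $\Gamma\Lotimes_\Lambda-\Lotimes_\Lambda\Gamma$
and use (\ref{eqn:epi}). We find that $\Gamma$ has a projective bimodule
resolution of length three, and that the image of $\eta$ in $\HH_3(\Gamma)$ is
an isomorphism $\Gamma^![3]\to\Gamma$. So $\Gamma$ is a Calabi--Yau order, and
is thus Azumaya at $E$ by \S\ref{sec:smooth}. This proves $e_E=1$.

Shrink $W$ so that $\Gamma$ is Azumaya. The Hochschild homology of an Azumaya
algebra is naturally that of its centre~\cite{CW}, so
$\HH_3(\Gamma)=H^0(W,\omega_W)$. Being an isomorphism, $\eta$ generates this
module. For the same reason $\eta$ generates $\omega_U$. Thus one rational
$3$-form generates both $\omega_X$ and $\omega_W$, i.e., $a(E;X)=0$.
\end{proof}

\begin{corollary}\label{cor:null}
Let $\Lambda$ be a terminal Calabi--Yau order and $F$ a coherent torsion
module. If every prime divisor in $\Supp F$ is $\Q$-Cartier, then $F$ is null.
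\end{corollary}
\begin{proof}
The statement is local on $X$ and Morita invariant. We may therefore assume
that any finitely many given projective modules have the form
$\Lambda\varepsilon_i$.

We first show that every finite length module is null. Suppose instead that
$\chi$ is nonzero on $K_x$. Arrange that the terms of projective resolutions of
the simple modules at $x$ have the above form. Modules of dimension at most $n$
represent finitely many classes in $K_x$. So there is a complex $F'$ supported
at $x$ such that $\chi(F',-)$ is nonzero on each of these classes that is not
null. Proposition~\ref{prop:moduli} applies to $F'$ and gives a crepant
divisor, a contradiction.

Condition (b) now holds for the given module $F$, and (a) holds after shrinking
$X$ around any given point. So (c) fails, as required.
\end{proof}

\section{The Euler form of a Calabi--Yau order}

In this section we prove Theorem~\ref{thm:euler}. Let $f\colon Y\to X$ be the
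$\Q$-factorial crepant model extracting all crepant divisors of $\Lambda$, and
let $\cA$ be the terminal Calabi--Yau order on it from
Corollary~\ref{cor:local}. The equivalence $\Phi=\bR f_*$ preserves $\chi$. For
an effective Cartier divisor $D$ and a complete curve $C$ on $Y$, put
$\cA_D=\cA/\cA(-D)$ and $G=\cA\otimes\cO_C$. Then
\begin{equation}\label{eqn:pairing}
 \chi(\cA_D,G)=\chi(G)-\chi(G(D))=-(\operatorname{rank}_CG)\,(D\cdot C).
\end{equation}

\subsection{The test for terminality}

If $\Lambda$ is terminal then the vanishing in Theorem~\ref{thm:euler}(1) is a
case of Corollary~\ref{cor:null}. Otherwise let $D$ be a positive Cartier
multiple of an exceptional divisor of $f$. By the negativity lemma
\cite[Lemma~3.39]{KM}, some curve $C$ contracted by $f$ has $D\cdot C\ne0$. The
complex $\Phi\cA_D$ is supported in dimension at most one, $\Phi G$ has finite
length cohomology, and $\chi(\Phi\cA_D,\Phi G)\ne0$ by (\ref{eqn:pairing}).
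Passing to cohomology modules proves part~(1).

\subsection{Counting crepant divisors}

\begin{lemma}\label{lem:isotropic}
If $F$ and $F'$ are coherent $\cA$-modules with complete supports of dimension
at most one, then $\chi(F,F')=0$.
\end{lemma}
\begin{proof}
All such modules are null by Corollary~\ref{cor:null}, and $\chi$ is
skew-symmetric on them by Serre duality (after applying $\Phi$, when the
supports lie in a fibre of $f$; this is the only case used below, and we assume
it). So we may work modulo finite length modules.

Let $\zeta$ be the generic point of a curve $C\subset Y$. We claim that
$\cA_\zeta$ has only one simple module. Let $S_1,S_2$ be distinct simple
modules, and extend them to coherent modules $F_1,F_2$ supported on $C$. Let
$s$ be a function near a closed point $y\in C$ whose only zero on $C$ is $y$.
Then
\[
 0=\chi\big(F_1,F_2\Lotimes\cO/(s)\big)=
 \length(\cO_{C,y}/(s))\sum_i(-1)^i\length\Ext^i_{\cA_\zeta}(S_1,S_2).
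\]
Here $\Hom$ and $\Ext^2$ vanish, by Serre duality at $\zeta$, so $\Ext^1$ does
too. The completion of $\cA_\zeta$ is thus a product with one factor for each
simple module. Its centre is local, which proves the claim.

Now let $C$ be a curve in the fibre. Apply \S\ref{sec:git} to an affine open
subset of $Y$ meeting $C$. As the quotient map from $\Rep$ is surjective, there
is an $n$-dimensional representation of $\cA_\zeta$ over a finite extension of
$\C(C)$ whose trace is the reduced trace. Let $\widetilde C$ be the nonsingular
complete curve with this function field, and extend the representation to an
$\cA$-stable vector bundle on $\widetilde C$. Write $F_C$ for its direct image
on $Y$. By the claim, the classes of the $F_C$ span the classes under
consideration over $\Q$, modulo finite length modules.

We have $\chi(F_C,F_C)=0$ by skew-symmetry. For $C\ne C'$, the number
$\chi(F_C,F_{C'})$ is a sum of local terms at the points of $\widetilde{C'}$
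lying over $C$. Each term vanishes by Lemma~\ref{lem:norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}(2)]
Use $\Phi$ to identify $K=K_x\otimes\Q$ with the rational Grothendieck group of
coherent $\cA$-modules supported on $f^{-1}(x)$. Let $K'\subset K$ be spanned
by the modules of dimension at most one. The two-dimensional components of the
fibre are the crepant divisors $E_1,\dots,E_g$ with centre $x$. As $\cA$ is
Azumaya at their generic points, $K/K'$ has the basis $\cA_{kE_i}$, for any
$k>0$ such that the $kE_i$ are Cartier.

By Lemma~\ref{lem:isotropic}, $K'$ is isotropic. The negativity lemma shows
that no nonzero combination of the $E_i$ has degree zero on every curve in the
fibre. So the induced pairing $K/K'\times K'\to\Q$ has rank $g$, by
(\ref{eqn:pairing}). The radical of $\chi$ is therefore a subspace of
codimension $g$ in $K'$, and $\chi$ has rank $2g$.
\end{proof}

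\begin{example}\label{ex:sklyanin}
Let $\Lambda$ be a noetherian connected graded PI algebra that is Calabi--Yau
of dimension three. It is a smooth order over its centre~\cite{SZ}, with one
simple module at the vertex. The locus where it fails to be terminal is closed
and $\C^*$-stable, so it is empty by Corollary~\ref{cor:local}.

For instance, let $\Lambda$ be a three-dimensional Sklyanin algebra whose
translation has finite order $n\ge4$ prime to $3$. Its centre is a hypersurface
$g^n+c(z_1,z_2,z_3)=0$ for a nonsingular cubic $c$, see~\cite{ST}. This variety
is not terminal, since the blow-up of the origin is crepant. We conclude that
the Brauer class ramifies along every exceptional divisor of discrepancy zero.

Now let $\mu_3$ act on $\Lambda$ through the grading. The order
$\Lambda\rtimes\mu_3$ is Calabi--Yau. It has three simple modules at the
vertex, and $\chi$ takes the values $\pm3$ on distinct ones, so $\chi$ has rank
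two. Thus for every such $n$ the Brauer class is unramified along exactly one
divisor of discrepancy zero over the vertex.
\end{example}

\section{Reduced norms of null modules}

We end with the lemma used in Proposition~\ref{prop:moduli} and
Lemma~\ref{lem:isotropic}. The setting is that of \S\ref{sec:moduli}.

\begin{lemma}\label{lem:norm}
Let $F$ be a null module with $\dim\Supp F\le1$. Let
$\gamma\colon R\to\C[[t]]$ be an arc whose generic point lies outside
$\Supp F$. Let $L$ be a free $\C[[t]]$-module of rank $n$ with a linear action
of $\Lambda$, such that $R$ acts through $\gamma$ and the trace is
$\gamma\circ\trd$. Then
\[
 \sum_i(-1)^i\length\Ext^i_\Lambda(F,L)=0 .
\]
\end{lemma}
\begin{proof}
Complete $R$, $\Lambda$ and $F$ at the image of the closed point of the arc.
The ring $R$ remains a normal domain. Let $(P_\bullet,\partial)$ be a finite
projective resolution of $F$, and let $P_+$ and $P_-$ be the sums of its even
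and odd terms. A projective module over the completion is determined by its
simple quotients, counted with multiplicity. Since $F$ is null, we may
therefore fix an isomorphism $\iota\colon P_-\to P_+$.

Choose $s\in R$ annihilating $F$ with $\gamma(s)\ne0$. After inverting $s$ the
complex has a contracting homotopy $h$, and $u=\iota\circ(\partial+h)$ is an
automorphism of $P_+[s^{-1}]$. Its class in $K_1$ is the torsion of the
complex, so $\Nrd u$ does not depend on $h$. At any height one prime of $R$ the
complex is already contractible, so $\Nrd u$ is a unit there. Hence
$\Nrd u\in R^*$ by normality.

The complex $\Hom_\Lambda(P_\bullet,L)$ consists of free $\C[[t]]$-modules and
is generically exact. Up to sign, the alternating sum of the lengths of its
cohomology is the valuation of the determinant of $u$ acting on
$\Hom_\Lambda(P_+,L)[t^{-1}]$. After adding an identity summand, we may regard
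$u$ as a matrix over $\Lambda[s^{-1}]$. The trace of $u^k$ on this space is
then $\gamma(\trd u^k)$ for all $k$. By Newton's identities the determinant is
$\gamma(\Nrd u)$, which has valuation zero.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
Existence of minimal models for varieties of log general type,
\emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[BKR]{BKR} T.~Bridgeland, A.~King and M.~Reid, The McKay correspondence
as an equivalence of derived categories, \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem[BH]{BH} K.~Brown and C.~Hajarnavis, Homologically homogeneous rings,
\emph{Trans. Amer. Math. Soc.} 281 (1984).

\bibitem[C+]{C+} D.~Chan et al., The minimal model program for b-log canonical
divisors and applications, arXiv:1707.00834.

\bibitem[CI1]{CI1} D.~Chan and C.~Ingalls, The minimal model program for orders
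over surfaces, \emph{Invent. Math.} 161 (2005).

\bibitem[CI2]{CI2} D.~Chan and C.~Ingalls, Some terminal orders on 3-folds,
arXiv:2607.02950.

\bibitem[CS]{CS} X.~Chen and S.~Sun, Algebraic tangent cones of reflexive
sheaves, \emph{Int. Math. Res. Not.} (2020).

\bibitem[CW]{CW} G.~Corti\~nas and C.~Weibel, Homology of Azumaya algebras,
\emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem[CrI]{CrI} A.~Craw and A.~Ishii, Flops of $G$-Hilb and equivalences of
derived categories by variation of GIT quotient, \emph{Duke Math. J.} 124
(2004).

\bibitem[IY]{IY} C.~Ingalls and T.~Yasuda, Log centres of noncommutative
crepant resolutions are Kawamata log terminal, preprint.

\bibitem[IR]{IR} O.~Iyama and I.~Reiten, Fomin--Zelevinsky mutation and tilting
modules over Calabi--Yau algebras, \emph{Amer. J. Math.} 130 (2008).

\bibitem[Ka1]{Ka1} Y.~Kawamata, Log crepant birational maps and derived
categories, \emph{J. Math. Sci. Univ. Tokyo} 12 (2005).

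\bibitem[Ka2]{Ka2} Y.~Kawamata, Derived McKay correspondence for $\GL(3,\C)$,
\emph{Adv. Math.} 328 (2018).

\bibitem[Ki]{Ki} A.~King, Moduli of representations of finite dimensional
algebras, \emph{Quart. J. Math.} 45 (1994).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{La} S.~Langton, Valuative criteria for families of vector bundles
on algebraic varieties, \emph{Ann. of Math.} 101 (1975).

\bibitem[LP]{LP} L.~Le Bruyn and C.~Procesi, Semisimple representations of
quivers, \emph{Trans. Amer. Math. Soc.} 317 (1990).

\bibitem[Re]{Re} I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[ST]{ST} S.~P.~Smith and J.~Tate, The center of the 3-dimensional and
4-dimensional Sklyanin algebras, \emph{K-Theory} 8 (1994).

\bibitem[SV]{SV} J.~T.~Stafford and M.~Van den Bergh, Noncommutative
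resolutions and rational singularities, \emph{Michigan Math. J.} 57 (2008).

\bibitem[SZ]{SZ} J.~T.~Stafford and J.~J.~Zhang, Homological properties of
(graded) Noetherian PI rings, \emph{J. Algebra} 168 (1994).

\bibitem[VdB]{VdB} M.~Van den Bergh, Non-commutative crepant resolutions, in
\emph{The legacy of Niels Henrik Abel}, Springer, 2004.

\end{thebibliography}

\end{document}
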